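# Non-BPS Bound States of Magnetic Monopoles of Arbitrary Charge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the essential spectrum of the Laplace operator on the moduli space of centred $SU(2)$ monopoles for every magnetic charge $k$ and electric charge $n$. On functions, we prove that there are infinitely many eigenvalues below it whenever $k$ does not divide $n$, and we find their asymptotic distribution. On differential forms, with $k$ and $n$ coprime, the essential spectrum begins at $\Sigma=1/(kk_1(k-k_1))$, where $k_1$ is the inverse of $n$ modulo $k$. The eigenvalues below $\Sigma$ gather at the levels $\Sigma(1-1/(4j^2))$, with multiplicities $16(j^2-1)+O(j^\epsilon)$. All of these sectors, which are related by S-duality, therefore carry asymptotically the same tower of non-BPS bound states.

## 1 Introduction

Most exact tests of electric-magnetic duality in Yang-Mills-Higgs (YMH) theory concern BPS states. A duality relates whole theories, however, and should also be visible in the rest of the spectrum. For slowly moving monopoles this becomes a precise question in spectral geometry. The relative motion of $k$ monopoles takes place on a complete hyperkähler manifold $M_k^0$ of dimension $4k-4$. The quantum Hamiltonian is its Laplace operator, acting on functions in the bosonic theory [11] and on differential forms in the $N=4$ supersymmetric theory [8, 20]. The electric charge $n$ selects a character of a group $\mathbb Z_k$ of isometries.

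For $k=2$ the metric is explicit [1], and Coulombic bound states were found by approximate and numerical methods in [11, 18]. Boulton, Schroers and Smedley-Williams [5] proved that there are infinitely many of them in three radial channels of the scalar Laplacian. They obtained a similar tower for the YMH equations linearised around one monopole, and suggested that the similarity reflects S-duality; see also [22]. Since S-duality relates all coprime pairs $(k,n)$, this suggestion calls for such a tower in every coprime sector.

For $k\ge3$ there is no explicit metric and no reduction to radial equations. The rigorous work known to us concerns the eigenvalue zero, which is the subject of Sen's conjecture [10, 13, 17, 19, 20]. We are not aware of an earlier proof that any positive eigenvalue exists.

In this paper we treat all charges. For forms, with $k\ge2$ and $n$ coprime, we prove that the essential spectrum is $[\Sigma,\infty)$ with $\Sigma$ as in the abstract, and that the number of eigenvalues below $\Sigma(1-1/(4\nu^2))$ is
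$$
16\sum_{2\le j<\nu}(j^2-1)+O(\nu^\epsilon)
$$
for every $\epsilon>0$, provided $\nu$ stays away from the integers (Theorem 14). The sum does not depend on $k$ or $n$. For functions, we obtain infinitely many bound states, with the leading term of their counting function, whenever $k\nmid n$ (Theorem 12).

The spectral arguments follow the geometric proofs of the HVZ and Zhislin theorems for atoms [7]. Most of the work lies in obtaining the necessary information about the metric. When all monopoles are far apart, it approaches the Gibbons-Manton metric [12], as proved by Bielawski [3]. For two clusters of bounded size, Bielawski [4] constructed an exponentially accurate approximation, defined implicitly by spectral curves. A description of all asymptotic regions was announced in [10], with the proof deferred to a sequel. We need the leading behaviour in all regions, and the explicit $1/r$ correction for two clusters whose size may grow with their distance $r$. We prove both. The ideas of reading off clusters from a rational map and of comparing metrics through their twistor lines come from [1, 2, 3, 4].

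In Sect. 2 we count the eigenvalues of a perturbed Coulomb problem. In Sect. 3 we show that the moduli space approaches products at infinity, and in Sect. 4 we compute the interaction of two clusters. The spectral theorems are proved in Sect. 5 and interpreted in Sect. 6.

## 2 Counting Coulombic bound states

The relative motion of two clusters will be governed by the following quadratic form. Let $\nabla$ be the rotation invariant connection on the line bundle of degree $2s$ over $\mathbb R^3\setminus\{0\}$, where $s\in\mathbb Z$. Fix $\mu,\kappa>0$, $0<a<\frac12$, $C_0\in\mathbb R$ and $R>2|C_0|+1$. Let $\mathcal K(\nu)$ be the largest dimension of a space of sections, compactly supported in $r=|x|>R$, on which
$$
\int\frac{1+C_0/r}{\mu}|\nabla f|^2+\Big(\frac{\mu\kappa^2}{4\nu^2}-\frac\kappa r+\frac{C_0}{r^{2-a}}\Big)|f|^2\,d^3x \tag{1}
$$
is negative definite.

**Lemma 1.** *Fix $\delta>0$. As $\nu\to\infty$ with $\operatorname{dist}(\nu,\mathbb Z)\ge\delta$,*
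$$
\mathcal K(\nu)=\sum_{|s|<j<\nu}(j^2-s^2)+O(\nu^{7a}).
$$
*Without the restriction on $\nu$ we have $\mathcal K(\nu)\sim\nu^3/3$. If $s=0$, even and odd functions each account for half of this leading term.*

*Proof.* Substitute $f=(1+C_0/r)^{-1/2}h$, rescale $r$ and $R$ by $\mu\kappa/2$, and separate variables. The angular eigenvalues are $\ell(\ell+1)-s^2$ with multiplicity $2\ell+1$, for $\ell\ge|s|$. Since $r^{a-2}\le\nu^{2a}(r^{-2}+\nu^{-2}r^{-1})$, the count for each $\ell$ lies between the numbers of eigenvalues below $-\nu^{-2}$ of the Dirichlet operators
$$
K_\pm=-\frac{d^2}{dr^2}+\frac{\ell(\ell+1)\pm A}{r^2}-\frac{2(1\mp A\nu^{-2})}{r}\quad\text{on }(R,\infty),\qquad A=C\nu^{2a}.
$$

We compare these with operators on $(0,\infty)$. For $K_-$, enlarging the interval can only raise the count. For $K_+$, take cut-offs with $\chi_1^2+\chi_2^2=1$, supported in $r>R$ and $r<2R$ respectively. The potential is positive on the support of $\chi_2$ when $\nu$ is large, and the localisation error is at most $C/r^2$. Multiplication by $\chi_1$ therefore shows that the count on $(R,\infty)$ is at least the count on $(0,\infty)$ with $A$ replaced by $A+C$.

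On $(0,\infty)$, the Coulomb problem with potential $\ell'(\ell'+1)/r^2-2Z/r$ has the eigenvalues $-Z^2/(\ell'+i)^2$, $i\ge1$. In our case $\ell'=\ell+O(A/(\ell+1))$ and $Z\nu=\nu+o(1)$. For $\ell\ge CA/\delta$, both counts are thus exactly the number of integers $j$ with $\ell<j<\nu$.

For the remaining $\ell$, the same formula bounds the count for $K_+$ below by $\nu-O(A)$. For $K_-$ we drop $\ell(\ell+1)$ and insert a Dirichlet condition at $r=A$, which changes the count by at most one. The interval $(R,A)$ contributes $O(A^{3/2})$. On $(A,\infty)$ we have $2Z/r+A/r^2\le 2Z/(r-A)$, which gives at most $\nu+1$. These values of $\ell$ cause a total error $O(A^{7/2})$.

Finally, $\sum_{\ell=|s|}^{j-1}(2\ell+1)=j^2-s^2$. The last two assertions follow from monotonicity in $\nu$ and by summing over even or odd $\ell$. ∎

## 3 Monopole moduli spaces near infinity

### 3.1 Monopoles and their rational maps

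We first state the results we use from the literature. Constants may always depend on $k$.

A monopole of charge $k$ is a finite energy solution of $*F=D\phi$ on $\mathbb R^3$ with $|\phi|=1-k/|x|+O(|x|^{-2})$. Here a basis of $su(2)$ with $[t_a,t_b]=\epsilon_{abc}t_c$ is orthonormal. One has $|\phi|<1$ and $\int|D\phi|^2=4\pi k$, and $D\phi$ and its covariant derivatives are bounded in terms of $k$ [1, 16].

The moduli space $M_k$ of framed monopoles is complete and hyperkähler, with a complex structure $I_u$ for each unit vector $u$. The group $\mathbb G=\mathbb R^3\times\mathbb R/2\pi\mathbb Z$ of translations and phases acts freely, and
$$
M_k=(\mathbb G\times M_k^0)/\mathbb Z_k,\qquad g_k=k(dX^2+d\theta^2)+g^0_k, \tag{2}
$$
where $X$ is the centre and $\theta$ the phase [1, 14]. This fixes our normalisation of the metric.

A sequence $m_\alpha\in M_k$ is *clustering*, of type $(k_1,\dots,k_l)$, if there are points $x^i=x^i_\alpha$ with the following properties. Their mutual distances tend to infinity, and the direction from $x^i$ to $x^j$ has a limit $e_{ij}$. The translates of $m_\alpha$ by $-x^i$ converge, smoothly on compact sets and up to gauge, to monopoles $m^i$ of charge $k_i\ge1$, with $\sum k_i=k$. A direction is *admissible* if it differs from all the $e_{ij}$.

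Every sequence has a clustering subsequence [1, Prop. 3.8]. By Taubes' existence theorem [16, Ch. IV], any $k$ points whose mutual distances exceed a constant are approximated by the zeros of a Higgs field: the zeros lie in the unit balls about the points, with degree one in each ball. Hence all types occur, with any prescribed diverging centres.

Next we recall the twistor description [1, 9, 14, 15], which is summarised in [4, Sect. 3]. Label $u$ by $\zeta=(u_1+iu_2)/(1+u_3)$. The *data* of a monopole at $\zeta$ are a monic polynomial $q(\eta)$ of degree $k$ and a unit $p\in\mathbb C[\eta]/(q)$, that is, a based rational map $p/q\in\mathrm{Rat}_k$. We regard the data as $k$ roots, each carrying a value of $p$. Splitting data into parts with disjoint roots, uniting such parts, and moving the roots by an affine map all make sense for multiple roots too.

The data identify the twistor space over $\zeta\in\mathbb C$ with $\mathrm{Rat}_k\times\mathbb C$. The holomorphic symplectic form is $\sum d\log p\wedge d\eta$, summed over the roots. For a fixed monopole, the coefficient of $\eta^{k-j}$ in $q$ is a polynomial in $\zeta$ of degree at most $2j$. An element $(x,\theta)\in\mathbb G$, with $z=x_1+ix_2$, acts by
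$$
\eta\mapsto\eta+\eta_x,\qquad \eta_x=z-2x_3\zeta-\bar z\zeta^2,\qquad p\mapsto e^{x_3+i\theta+\bar z\zeta}p .
$$
Rotations act on each root and its value as they do for $M_1=\mathbb G$. The means of $\eta$ and $\log p$ over the roots give the data of $(X,\theta)$.

For $\zeta\ne0$ we also use
$$
\xi=-\eta/2\zeta,\qquad P=e^{-\xi}p .
$$
The data at the antipode $\zeta^*=-1/\bar\zeta$ are obtained from those at $\zeta$ by
$$
(\xi,P)\mapsto(\bar\xi,(-1)^{k-1}/\bar P). \tag{3}
$$
The sign is constant on $M_k$ and can be read off from the axially symmetric monopole, which has $p=1$ and $\xi=i\pi(j-\frac{k+1}2)$, $1\le j\le k$. For $|\zeta|=1$, the pair $(\xi,P)$ is the pair $(\eta,p)$ of a frame with third axis $u$, and
$$
\Omega_u=\sum d\xi\wedge d\log P=\omega_{e_3\times u}+i\omega_{e_3}, \tag{4}
$$
where $\omega_v$ is the Kähler form of $I_v$.

Finally, the data at $\zeta=0$ arise by scattering. The equation $(D_3-i\phi)s=0$ in the fundamental representation has solutions $s_\pm$, holomorphic in $z$, with
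$$
|s_\pm|\,e^{|t|/2}|t|^{-k/2}\to1\quad\text{as }t=x_3\to\pm\infty. \tag{5}
$$
They are unique up to constant phases. The function $s_+\wedge s_-$ has the same divisor as $q(z)$, and $s_-\equiv ps_+$ modulo $q$, up to a constant phase.

### 3.2 Clusters and their scattering data

For a clustering sequence put $d(x)=1+\min_i|x-x^i|$ and $\hat\phi=\phi/|\phi|$.

**Lemma 2.** *There are constants $R$ and $C$ such that, for large $\alpha$ and $d\ge R$,*
$$
|D\hat\phi|\le Ce^{-d/2},\qquad \Big||\phi|-1+\sum_i\frac{k_i}{|x-x^i|}\Big|\le \frac{C}{d^{2}}.
$$

*Proof.* The limits $m^i$ account for all the energy. So $\int_{d>R/2}|D\phi|^2$ is small for large $R$ and $\alpha$. By the uniform bounds on derivatives, $D\phi$ and $DD\phi$ are uniformly small on $d\ge R$. So is
$$
1-|\phi(x)|^2=\frac1{2\pi}\int\frac{|D\phi(y)|^2}{|x-y|}\,d^3y .
$$
Where these quantities are small, the Bochner formula for $w=[\phi,D\phi]$ gives $\Delta|w|^2\ge|w|^2$, as in [16, Ch. IV]. Comparison with $C\sum_i e^{-|x-x^i|}$ proves the first bound.

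The curvature of an eigenbundle of $\phi$ defines a divergence free vector field on $d\ge R$. It equals $\nabla|\phi|+O(|D\hat\phi|^2)$ and has flux exactly $4\pi k_i$ around $x^i$. Hence $h=|\phi|-1+\sum k_i/|x-x^i|$ satisfies $\nabla h=b+O(e^{-d})$, where $b$ is divergence free and has no flux through any boundary sphere. Extend $h$ and $b$ over the balls with uniform bounds, keeping $b$ divergence free. Then $\Delta h$ is the divergence of a field of size $O(e^{-d})$, and $h$ vanishes at infinity. Convolution with the gradient of the Newton kernel gives $h=O(d^{-2})$. ∎

By Lemma 2 and compactness, $|\phi|>\frac12$ beyond a fixed distance from the zeros of $\phi$, for all monopoles in $M_k$. Tangent vectors to $M_k$ solve an elliptic system with uniformly bounded coefficients, so their supremum is bounded by a multiple of their $L^2$ norm. Thus $|\phi(x)|$ is uniformly Lipschitz on $M_k$. Dividing a path into short steps, we find:

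(Z) *Along a path of length $L$ in $M_k$, the zeros of $\phi$ stay within $C(1+L)$ of the initial zeros.*

In particular, a sequence at bounded distance from a clustering sequence has a subsequence which clusters with the same centres and charges.

**Lemma 3.** *Let $u$ be admissible. After translation of $m_\alpha$ by $-x^i$, exactly $k_i$ roots in the direction $u$ stay bounded. The corresponding part of the data converges to the data of $m^i$, once $p$ is divided by suitable constants of modulus*
$$
c_i=\prod_{j\ne i}\Big(\frac{1+u\cdot e_{ij}}{1-u\cdot e_{ij}}\Big)^{k_j/2}.
$$
*The convergence is locally uniform in $u$.*

*Proof.* We may take $x^i=0$ and $u=e_3$. A convergent sequence of directions is reduced to this case by rotations, which gives the uniformity.

Restrict $z$ to a disc. By admissibility, $d\ge c|t|$ on the half-lines $|t|\ge T$ over this disc, for $T$ large. In a frame of eigenvectors of $\phi$, the scattering equation is diagonal up to $O(|D\hat\phi|)$. A decaying solution therefore makes an exponentially small angle with the decaying eigenline, and Lemma 2 gives
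$$
\partial_t\log|s_+|=-\frac12+\sum_j\frac{k_j}{2|x-x^j|}+O(t^{-2}),\qquad t\ge T,
$$
and likewise for $s_-$. We integrate using (5) and the formula
$$
\int_0^t\frac{dt'}{|t'u-y|}=\log\frac{2t}{|y|-u\cdot y}+o(1)\qquad(t\to\infty).
$$
The result is
$$
\log\frac{|s_\pm(z,\pm T)|}{A_\pm}=-\frac T2+\frac{k_i}2\log T+O(1/T)+o(1),\qquad A_\pm=\prod_{j\ne i}\Big(\frac{|x^j|\mp u\cdot x^j}{2}\Big)^{k_j/2},
$$
where $o(1)$ now refers to $\alpha\to\infty$ at fixed $T$.

The holomorphic solutions $s_\pm/A_\pm$ are thus locally bounded. Every subsequential limit satisfies (5) for $m^i$, and so is the corresponding solution for $m^i$ up to a phase. Hurwitz's theorem gives the convergence of the roots. Since the limit of $s_+/A_+$ has no zeros, the congruence $s_-\equiv ps_+$ gives the convergence of $p$. Finally, $A_-/A_+\to c_i$. ∎

### 3.3 Product limits

Fix a clustering sequence and an admissible direction $u$, and let $Y=M_{k_1}\times\dots\times M_{k_l}$ carry the product metric $g_Y$. For fixed $R$ and large $\alpha$, the data of each monopole in the ball $B(m_\alpha,R)$ split into $l$ parts. Translate the $i$th part by $-x^i$ and divide $p$ by $c_i$. This defines a map $\Psi_\alpha$ from the ball to $Y$. It is injective and $I_u$-holomorphic, preserves the holomorphic symplectic form, and commutes with $\mathbb G$.

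**Theorem 4.** *For every $R$, the tensors $\Psi_\alpha^*g_Y-g_k$ tend to zero with all derivatives on $B(m_\alpha,R)$. As $R$ increases, the images eventually contain any given compact subset of $Y$. In particular, $M_k$ has bounded geometry.*

*Proof.* Take $u=e_3$. By (Z) and Lemma 3, the image of $B(m_\alpha,2R)$ stays in a compact set. Holomorphic functions are harmonic and $M_k$ is Ricci flat, so the gradient estimate [6] bounds $d\Psi_\alpha$ on $B(m_\alpha,R)$. Since $\Psi_\alpha$ preserves volume, the inverse of $d\Psi_\alpha$ is bounded too.

The metrics $\Psi_{\alpha*}g_k$ are therefore Ricci flat Kähler metrics, uniformly equivalent to $g_Y$ on balls of a definite size about the image points. The local form of Calabi's estimate [21] bounds all their derivatives. Let $g'$ be a subsequential limit on such a ball. It is hyperkähler, with the same complex structure $I_u$ and holomorphic symplectic form as $g_Y$. We must show that $g'=g_Y$.

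Let $f=f_0+\zeta f_1+\cdots$ be one of the $k$ non-leading coefficients of the polynomials $q$ of the factors of $Y$. Lemma 3 applies to all small $\zeta$, and $q$ does not depend on phases. So $f$ is a locally uniform limit of holomorphic functions on the twistor spaces of $\Psi_{\alpha*}g_k$. It is therefore holomorphic on the twistor spaces of both $g'$ and $g_Y$.

The $(0,1)$-vectors at $\zeta$ have the form $V+\zeta JV$, where $V$ is of type $(0,1)$ for $I_u$ and $J$ is a complex structure anticommuting with $I_u$. Hence $df_0(JV)=-df_1(V)$ for both metrics, and $df_0\circ J$ is the same for both. The $df_0$ span a Lagrangian subspace. Together with the $df_0\circ J$ and the complex conjugates of both, they span the complexified cotangent space. As $J$ is real and $J^2=-1$, the two metrics have the same $J$. The Kähler form of $J$ is fixed by the holomorphic symplectic form, so $g'=g_Y$.

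The claim about the images follows from completeness of $M_k$ by lifting paths. Bounded geometry follows because every sequence has a clustering subsequence. ∎

## 4 The metric for two distant clusters

### 4.1 Two preliminary estimates

We write $B_\rho$, $\rho\ge1$, for the ball about a fixed centred monopole, or about a fixed pair of them, and put $\mathbb A=\{\frac12\le|\zeta|\le2\}$.

**Lemma 5.** *On $B_\rho\subset M_k$, and for $|\zeta|\le2$, the roots are $O(\rho)$ and the coefficients of $p$ and of $p^{-1}$ modulo $q$ are at most $e^{C\rho}$. The metric $g_k$ agrees with the Euclidean metric on the coefficients of $p$ and $q$ to within a factor $e^{C\rho}$.*

*Proof.* If the first assertion failed, it would fail along a clustering sequence, whose centres are $O(\rho)$ by (Z). Choose a circle $|\zeta|=t\in(2,3)$ of admissible directions. On it, Lemma 3 gives the bounds for each part of the data, and uniting the parts costs only a power of $\rho$. The maximum principle extends the bounds on the coefficients, and hence on the roots, to the disc.

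The gradient estimate now bounds the differentials of the coefficients by $e^{C\rho}$. Their wedge product is a constant multiple of $\prod p(\text{roots})$ times the top power of the symplectic form. Its length is thus at least $e^{-C\rho}$, which gives the reverse bound. ∎

The next lemma says that a small holomorphic disc which almost satisfies the reality condition is close to a twistor line.

**Lemma 6.** *Let $Y$ be hyperkähler with bounded geometry. There are $\delta_0,C>0$ with the following property. Suppose $f:\{|\zeta|\le2\}\to Y$ defines a holomorphic section of the twistor space, its image has diameter at most $\delta_0$, and $\operatorname{dist}(f(\zeta),f(\zeta^*))\le\varepsilon$ on $\mathbb A$. Then the image has diameter at most $C\varepsilon$.*

*Proof.* Work in normal coordinates at $f(0)$. Both $f(\zeta)$ and $f(\zeta^*)$ solve $df+I_\zeta(f)\,df\,j=0$, where $j$ is the complex structure of the sphere. Interior estimates bound $df$ on $|\zeta|\le\frac32$. Interpolate between the two maps in $\frac23\le|\zeta|\le\frac32$ to obtain a map $\tilde f$ on the sphere with $\tilde f(\zeta^*)=\tilde f(\zeta)$. If $\bar\partial_0$ is the operator with $I_\zeta$ frozen at the origin of the chart, then
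$$
|\bar\partial_0\tilde f|\le C\delta_0|d\tilde f|+C\varepsilon .
$$
This is the Cauchy-Riemann operator of the twistor space of flat space. Its antipodally invariant solutions are the real twistor lines, which are the constant maps. Ellipticity gives $\|d\tilde f\|_{L^4}\le C\|\bar\partial_0\tilde f\|_{L^4}$. For small $\delta_0$ it follows that $\|d\tilde f\|_{L^4}\le C\varepsilon$, and Sobolev embedding completes the proof. ∎

### 4.2 The metric near a given separation

Fix $k=k_1+k_2$ and $0<\epsilon<\frac1{20}$. Let $Y=M_{k_1}\times M_{k_2}$, let $r$ be large, and put $\rho=r^{2\epsilon}$. Write $i'=3-i$ and
$$
v_i=1-\frac{k_{i'}}r,\qquad W=\begin{pmatrix}k_1&0\\0&k_2\end{pmatrix}-\frac{k_1k_2}r\begin{pmatrix}1&-1\\-1&1\end{pmatrix}. \tag{6}
$$

We consider clusters near $re_3$ and $0$. Suppose that the data of $m\in M_k$ at $\zeta\in\mathbb A$ have $k_1$ roots with $|\xi-r|<r/4$ and $k_2$ roots with $|\xi|<r/4$. Use the coordinates $\xi^{(1)}=\xi-r$ and $\xi^{(2)}=\xi$ on the two groups, and let $b_1,b_2$ be their means. Define $F_\zeta(m)\in Y$ to be the pair of monopoles whose data at $\zeta$ are
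$$
\hat\xi^{(i)}=\xi^{(i)}-\frac{k_{i'}}r\big(\xi^{(i)}-b_{i'}\big),\qquad \hat P^{(1)}=\zeta^{-k_2}P,\qquad\hat P^{(2)}=\zeta^{k_1}P. \tag{7}
$$
The map $F_\zeta$ is injective and $I_\zeta$-holomorphic, and $F_{\zeta^*}=F_\zeta$ by (3). Inverting (7) and using Lemma 5, we see that $F_1$ maps $U=F_1^{-1}(B_\rho)$ diffeomorphically onto $B_\rho$.

**Lemma 7.** *For large $r$ and $m\in U$, the point $F_\zeta(m)$ is defined for all $\zeta\in\mathbb A$ and lies within $O(\rho^3/r^2)$ of $F_1(m)$.*

*Proof.* Suppose first that

(a) $F_\zeta(m)$ is defined and at distance less than $1$ from $F_1(m)$ for all $\zeta\in\mathbb A$.

We construct a holomorphic disc close to $\zeta\mapsto F_\zeta(m)$. Recall that the first $2k$ coefficients of $p/q=\sum_{j\ge0} a_j\eta^{-j-1}$ identify $\mathrm{Rat}_k$ with the set where the Hankel determinant $\det(a_{i+j})_{0\le i,j<k}$ is non-zero. This determinant equals $\pm\prod p(\text{roots})$, and the inverse map is polynomial in the $a_j$ and the reciprocal of the determinant.

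Take the first $2k_1$ coefficients of $(-2r)^{k_2}e^{-r}p/q$, expanded in the variable $\eta+2r\zeta$. They are entire functions of $\zeta$. On $\mathbb A$ we compute them as sums of residues. By Lemma 5, the second group of roots contributes $O(e^{-r/2})$. The first group contributes the coefficients of the element of $\mathrm{Rat}_{k_1}$ with numerator
$$
\hat P^{(1)}e^{\xi^{(1)}}\prod_{j=1}^{k_2}\Big(1+\frac{\xi^{(1)}-\xi^{(2)}_j}{r}\Big)^{-1}. \tag{8}
$$
Similarly, take the first $2k_2$ coefficients of $(2r)^{k_1}(p^{-1}\bmod q)/q$ in the variable $\eta$. Up to $O(e^{-r/2})$, they belong to the element of $\mathrm{Rat}_{k_2}$ whose numerator is the reciprocal of
$$
\hat P^{(2)}e^{\xi^{(2)}}\prod_{j=1}^{k_1}\Big(1-\frac{\xi^{(2)}-\xi^{(1)}_j}{r}\Big). \tag{9}
$$
Both Hankel determinants have modulus at least $e^{-C\rho}$ on $\mathbb A$. Suppose that

(b) neither determinant vanishes in $|\zeta|\le2$.

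Then the coefficients define holomorphic discs in $\mathrm{Rat}_{k_1}$ and $\mathrm{Rat}_{k_2}$. Invert the numerator of the second, and apply the linear map in (7) to the roots. Written in terms of $\eta$, that map is regular at $\zeta=0$. We obtain a holomorphic section $f_m$ of the twistor space of $Y$ over $|\zeta|\le2$.

Both (8) and (9) have the form $\hat P\exp(\hat\xi+h(\hat\xi))$, where $h$ is holomorphic and is $O(\rho^2/r^2)$ for arguments of size $O(\rho)$. On $\mathbb A$, therefore, $f_m(\zeta)$ differs from $F_\zeta(m)$ in two ways. One is a change of the coefficients by $O(e^{-r/3})$, which is negligible by Lemma 5. The other is multiplication of $p$ by $e^h$. This is the time one flow of the Hamiltonian $\sum H(\text{roots})$, where $H'=h$ and $H(0)=0$. The Hamiltonian is holomorphic and $O(\rho^3/r^2)$ on $B_{4\rho}$, so its gradient obeys the same bound on $B_{3\rho}$. Thus
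$$
\operatorname{dist}(f_m(\zeta),F_\zeta(m))\le C\rho^3/r^2\qquad\text{on }\mathbb A .
$$
Suppose finally that

(c) the image of $f_m$ has diameter less than $\delta_0$.

Since $F_{\zeta^*}=F_\zeta$, Lemma 6 then improves the bounds in (a) and (c) to $O(\rho^3/r^2)$.

Conditions (a)–(c) are open in $U$. They are also closed, by this improvement, Lemma 5, and Hurwitz's theorem for the determinants. As $U$ is connected, it remains to find one point of $U$ which satisfies them.

Let $m_r$ be a Taubes monopole for a fixed configuration of $k_2$ points together with a fixed configuration of $k_1$ points translated by $re_3$. Any sequence $r\to\infty$ has a subsequence to which Lemma 3 applies, with $c_1=|\zeta|^{k_2}$ and $c_2=|\zeta|^{-k_1}$. Along a further subsequence, the data of $F_\zeta(m_r)$ converge on a neighbourhood of $\mathbb A$ to those of $(m^1,m^2)$, multiplied by factors of modulus one. These factors are holomorphic in $\zeta$, hence constant. By the maximum principle, the coefficients defining $f_{m_r}$ converge on the whole disc to those of a twistor line. So $m_r$ lies in $U$ and satisfies (a)–(c) for all large $r$. ∎

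Let $\hat X_i,\theta_i$ be the centres and phases on $Y$, and define the hyperkähler metric
$$
g_{Y,r}=\sum_i v_i^{-1}g^0_{k_i}+\sum_{i,j}(W^{-1})_{ij}k_ik_j\,(d\hat X_i\cdot d\hat X_j+d\theta_i\,d\theta_j).
$$
We say that an estimate holds *in $C^\infty$* if derivatives of each order obey it too.

**Lemma 8.** *On $F_1^{-1}(B_{\rho-3})$, the maps $F_\zeta$ with $|\zeta|=1$ agree up to $O(\rho^3/r^2)$ in $C^\infty$, and $F_1^*g_{Y,r}=g_k+O(\rho^3/r^2)$ in $C^\infty$.*

*Proof.* We claim that, for large $r$ and each such $m$, some $F_\zeta$ with $|\zeta|=1$ satisfies $|dF_\zeta|\le2$ on $B(m,1)$. Otherwise there are counterexamples $m_\alpha$, with $r\to\infty$, such that $m_\alpha$ and both components of $F_1(m_\alpha)$ are clustering. Choose $\zeta$ on the unit circle admissible for all three sequences. By Lemma 7, $F_\zeta(m_\alpha)$ approaches $F_1(m_\alpha)$.

Use the maps of Theorem 4 in this direction as charts on the source and the target. They sort the roots into corresponding groups, since (7) multiplies differences of roots within each part by $1+O(1/r)$. In these charts $F_\zeta$ multiplies $P$ by a constant on each group and moves the roots by an affine map with linear part $1+O(1/r)$. It takes a bounded sequence to a bounded sequence. A subsequence therefore converges to the action of an element of $\mathbb G^l$, which is an isometry. By Theorem 4 this is a contradiction.

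The claim and Lemma 7 show that $B(m,1)\subset U$, and that on this ball all the $F_\zeta$ with $|\zeta|=1$ are uniformly close to a map with Lipschitz constant $2$. They are holomorphic for Kähler structures, and hence harmonic. Bounded geometry and interior estimates bound all their derivatives. In local coordinates, the difference of two of them solves a homogeneous linear elliptic system with controlled coefficients. This proves the first assertion.

Let $w_i$ be the mean of $\log P$ over the $i$th group. In (7), the quantities $\xi^{(i)}-b_i$ are multiplied by $v_i$, while $k_i\hat b_i=\sum_jW_{ij}b_j$. If $\Omega^0_{u,i}$ is the form (4) of $M^0_{k_i}$, it follows that
$$
F_{\zeta*}\Omega_u=\sum_iv_i^{-1}\Omega^0_{u,i}+\sum_{i,j}(W^{-1})_{ij}k_ik_j\,d\hat b_i\wedge dw_j .
$$
This is exactly the form (4) of $g_{Y,r}$. Taking $\zeta=1$ and $\zeta=i$, we see that $F_1$ matches all three Kähler forms up to $O(\rho^3/r^2)$. These forms determine the metric algebraically. ∎

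### 4.3 The asymptotic metric

We now let the separation vary. Consider triples $(y_1,y_2,e)$, where $y_i\in M_{k_i}$ has centre $X_i$, the vector $x=X_1-X_2$ has length $r>k$, and $e$ is an oriented orthonormal frame with $e_3=x/r$. Let $\mathcal C$ be the quotient by the circle which rotates $e$ about $e_3$ through an angle $\varphi$ and shifts the phases by $(k_2\varphi,-k_1\varphi)$. Using (6), define
$$
g_{\mathcal C}=\sum_iv_i^{-1}g^0_{k_i}+\sum_{i,j}\big(W_{ij}\,dX_i\cdot dX_j+(W^{-1})_{ij}\,\vartheta_i\vartheta_j\big), \tag{10}
$$
where
$$
\vartheta_1=k_1(d\theta_1-k_2\,e_2\cdot de_1),\qquad\vartheta_2=k_2(d\theta_2+k_1\,e_2\cdot de_1).
$$
The second sum is a Gibbons-Manton metric. The factors $v_i$ express the fact that each cluster lowers the Higgs field seen by the other.

If $k_1=k_2$, there is an isometric *exchange* $(y_1,y_2,e)\mapsto(y_2,y_1,(e_1,-e_2,-e_3))$. Let $d_{\rm int}$ be the distance from the base point in $M_{k_1}/\mathbb G\times M_{k_2}/\mathbb G$, and put $\mathcal C_R=\{r>R,\ d_{\rm int}<r^\epsilon\}$.

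**Theorem 9.** *For large $R$ there is a $\mathbb G$-equivariant map $G:\mathcal C_R\to M_k$ with*
$$
G^*g_k=g_{\mathcal C}+O(r^{-2+6\epsilon})\quad\text{in }C^\infty .
$$
*It is an open embedding, after division by the exchange if $k_1=k_2$. The images for different unordered pairs $\{k_1,k_2\}$ are disjoint. Every clustering sequence of type $(k_1,k_2)$ eventually lies in the image, with $d_{\rm int}$ bounded and $r\to\infty$.*

*Proof.* For a direction $u$ nearly perpendicular to $x$, define $G_u(y_1,y_2,e)$ as follows. Take the data of $y_i$ in the direction $u$, in a frame with third axis $u$. Dilate the roots about their mean by $1/v_i$. Multiply $p$ by $\lambda^{k_2}$ for $i=1$ and by $\lambda^{-k_1}$ for $i=2$, where
$$
\lambda=\frac{u\cdot e_1+iu\cdot e_2}{1+u\cdot e_3}.
$$
Then unite the two parts. The map $G_u$ descends to $\mathcal C$, commutes with $\mathbb G$, and is invariant under the exchange.

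Fix centres $X_1^*,X_2^*$ at distance $r_*$, and choose Euclidean coordinates in which they are $(0,0,r_*)$ and $0$. Use Sect. 4.2 with $r=r_*$. Consider the region where $|X_i-X_i^*|$ and $d_{\rm int}$ are at most $Cr_*^\epsilon$. Trivialise $\mathcal C$ there by the frame obtained from the standard one by the shortest rotation. Let $\Lambda$ be the map to $Y$ which moves the centres to the points $\hat X_i$ given by
$$
k_i\hat X_i=\sum_jW_{ij}(r_*)(X_j-X_j^*).
$$
Then $\Lambda^*g_{Y,r_*}=g_{\mathcal C}+O(\rho/r^2)$ in $C^\infty$.

If $u$ corresponds to a point $\zeta$ of the unit circle, then $\log\lambda=\log\zeta-u\cdot x/r_*+O(\rho^2/r^2)$. Substituting in (7), we find that $F_\zeta G_u$ is $\Lambda$ followed by translations and phases of size $O(\rho^2/r^2)$ and by dilations of the roots about their means by $1+O(\rho/r^2)$. The parameters depend only on $x$, and their derivatives obey the same bounds.

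Such a dilation is generated by $I_u$ applied to a rotational Killing field of $M^0_{k_i}$. This field is $O(\rho)$ on $B_\rho$ by [13, Sect. 4.2], and so are its derivatives by elliptic estimates. Hence $F_\zeta G_u=\Lambda+O(\rho^2/r^2)$. Since $F_\zeta$ is injective, Lemma 8 yields
$$
G_u=F_1^{-1}\Lambda+O(\rho^3/r^2)\quad\text{in }C^\infty,\qquad\text{for all }u\perp X_1^*-X_2^*. \tag{11}
$$

Cover $\{|x|>R\}$ by unit balls with centres $x_\beta$ and bounded overlap. Choose directions $u_\beta\perp x_\beta$ and a partition of unity with bounded derivatives, all invariant under $x\mapsto-x$. Any two vectors have a common perpendicular $u$. Applying (11) at $x_\beta$ and at $X_1^*-X_2^*$, we see that $G_{u_\beta}$ also satisfies (11) over its ball. Let $G$ be the Riemannian centre of mass of the maps $G_{u_\beta}$, weighted by the partition of unity. It satisfies (11) in every region of the above kind. This gives the estimate for the metric, and shows that $G$ is injective on each such region.

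Each image point is within distance $O(r^\epsilon)$ of a Euclidean transform of $m_r$. By (Z), the zeros of its Higgs field lie within $O(r^\epsilon)$ of $X_1$ and $X_2$, with degrees $k_1$ and $k_2$. Two points with the same image therefore have the same type and, up to the exchange, lie in a common region. So they coincide.

For a clustering sequence of type $(k_1,k_2)$, take $X_i^*=x^i$. By Lemma 3, $F_1(m_\alpha)$ is bounded, and (11) gives the last assertion. ∎

## 5 Bound states of the Laplace operators

### 5.1 The essential spectrum

For a charge $\gamma=(k,n)$, the character $e^{in\theta}$ of $\mathbb G$ defines a flat line bundle on $M_k/\mathbb G=M_k^0/\mathbb Z_k$. Let $H_\gamma\ge0$ be the Laplace operator with coefficients in this bundle, acting either on functions or on forms of all degrees. Equivalently, it is the Laplacian of $M^0_k$ on one eigenspace of $\mathbb Z_k$. By completeness it is essentially selfadjoint. For $k=1$ it is the zero operator on $\mathbb C$.

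Let $Q$ be the quadratic form of $H_\gamma$ and $E(\gamma)$ the bottom of its spectrum. For a decomposition $\gamma=\gamma_1+\dots+\gamma_l$, with $l\ge2$ and all $k_i\ge1$, put
$$
T(\gamma_1,\dots,\gamma_l)=\sum_iE(\gamma_i)+\sum_ik_i\Big(\frac{n_i}{k_i}-\frac nk\Big)^2 .
$$
Only finitely many of these thresholds lie below any bound. For $k\ge2$ let $\Sigma(\gamma)$ be the smallest.

**Theorem 10.** *On functions and on forms, $\sigma_{\rm ess}(H_\gamma)=[\Sigma(\gamma),\infty)$.*

*Proof.* Consider the corresponding operator on $Y/\mathbb G$, for $Y=\prod M_{k_i}$ with $l\ge2$. Decompose it according to the charges $n_i$ of the factors, with $\sum n_i=n$. By (2), each summand consists of copies of
$$
\sum_iH_{\gamma_i}+\sum_i\frac{n_i^2}{k_i}-\frac{n^2}k-\Delta_{\mathbb R^{3l-3}},
$$
whose spectrum is $[T(\gamma_1,\dots,\gamma_l),\infty)$. All types of clustering occur, and the maps of Theorem 4 are equivariant. They carry compactly supported approximate eigenvectors to infinity in $M_k/\mathbb G$. Hence $[\Sigma,\infty)\subset\sigma_{\rm ess}$.

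For the converse we prove a more general statement.

(L) *Let $S\subset M_k/\mathbb G$. Suppose that all thresholds belonging to the types of divergent clustering sequences in $S$ are at least $\lambda$. Then, for each $\lambda'<\lambda$, we have $Q(f)\ge\lambda'\|f\|^2$ for $f$ supported in $S$ outside a suitable compact set.*

By volume doubling there is a Lipschitz partition $\sum\chi_\beta^2=1$, subordinate to balls of radius $L$, with $\sum|d\chi_\beta|^2\le C/L^2$. For fixed $L$, Theorem 4 shows that the lowest Dirichlet eigenvalue of a ball which meets $S$ is at least $\lambda-o(1)$ as the ball goes to infinity. The IMS formula
$$
Q(f)=\sum_\beta Q(\chi_\beta f)-\int\sum_\beta|d\chi_\beta|^2|f|^2 \tag{12}
$$
gives (L) when $L$ is large. Taking $S=M_k/\mathbb G$ and using Persson's characterisation of the essential spectrum [7] completes the proof. ∎

### 5.2 Eigenvalues below a two-cluster threshold

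Let $N(\lambda)$ be the number of eigenvalues of $H_\gamma$ below $\lambda$, counted with multiplicity. For $\gamma=\gamma_1+\gamma_2$ put
$$
s=n_1k_2-n_2k_1,\qquad\mu=\frac{k_1k_2}k,\qquad\kappa=\frac{s^2}{k_1k_2}+k_2E(\gamma_1)+k_1E(\gamma_2).
$$
Then $T(\gamma_1,\gamma_2)=E(\gamma_1)+E(\gamma_2)+s^2/(kk_1k_2)\le\kappa$.

Suppose that every decomposition attaining $\Sigma=\Sigma(\gamma)$ has two parts. In such a minimising pair, $E(\gamma_i)<\Sigma(\gamma_i)$ whenever $k_i\ge2$, since otherwise $\gamma_i$ could be split further at no cost. So $E(\gamma_i)$ is an isolated eigenvalue, of finite multiplicity $d_i$. Put $D=d_1d_2$ for functions and $D=16d_1d_2$ for forms, and halve this number if $\gamma_1=\gamma_2$.

**Theorem 11.** *Suppose that $\Sigma>0$ and that every decomposition attaining $\Sigma$ has two parts. Then*
$$
N(\lambda)\sim\frac1{24}\Big(\sum D\,\mu^{3/2}\kappa^3\Big)(\Sigma-\lambda)^{-3/2}\qquad\text{as }\lambda\uparrow\Sigma, \tag{13}
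$$
*where the sum runs over the unordered minimising pairs and is positive. If there is only one such pair, and $\gamma_1\ne\gamma_2$, then for all $\epsilon',\delta>0$*
$$
N\Big(\Sigma-\frac{\mu\kappa^2}{4\nu^2}\Big)=D\sum_{|s|<j<\nu}(j^2-s^2)+O(\nu^{\epsilon'}),\qquad\operatorname{dist}(\nu,\mathbb Z)\ge\delta. \tag{14}
$$

*Proof.* We begin with the model. Put $V=1-k/r$. The centre of mass and the total phase split off from (10), leaving
$$
v_1^{-1}g^0_{k_1}+v_2^{-1}g^0_{k_2}+\mu V\,dx^2+\mu V^{-1}(d\theta_1-d\theta_2-k\,e_2\cdot de_1)^2 .
$$
For the last two terms use the orthonormal coframe proportional to $dx_1,dx_2,dx_3$ and the displayed one-form. It generates an exterior algebra of dimension 16. Up to $O(r^{-2})$, the Levi-Civita connection is trivial in this coframe and is that of $g^0_{k_i}$ on the other summands. To the same accuracy, the curvature is that of the fibre metrics $v_i^{-1}g_{k_i}^0$. We absorb the square root of the volume density, whose logarithmic derivative is $O(r^{-2})$, into the wave function.

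Decompose into channels $(n_1,n_2)$. In each, the wave function is a section $f$ of the line bundle of Sect. 2, with values in the tensor product of the Hilbert spaces of $H_{\gamma_1}$ and $H_{\gamma_2}$, and of $\mathbb C^{16}$ in the case of forms. Let $q_0(f)$ be the sum over the channels of
$$
\frac{\|\nabla f\|^2}{\mu V}+\frac{s^2V}{kk_1k_2}\|f\|^2+v_1\langle H_{\gamma_1}f,f\rangle+v_2\langle H_{\gamma_2}f,f\rangle .
$$
The Weitzenböck formula, bounded geometry and Theorem 9 show that, for $f$ supported in $\mathcal C_R/\mathbb G$,
$$
\Big|Q(f)-\int q_0(f)\,d^3x\Big|\le C\int r^{-2+6\epsilon}\big(q_0(f)+\|f\|^2\big)\,d^3x. \tag{15}
$$
Here the $L^2$ spaces of the two nearby metrics are identified by the natural pointwise unitary map. If $k_1=k_2$, we keep only sections invariant under the exchange.

Let $\Pi$ be the projection onto the ground states of the clusters in the minimising channels. It does not depend on $x$, so $q_0(f)=q_0(\Pi f)+q_0(\Pi^\perp f)$. For some $c>0$,
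$$
q_0(\Pi f)=\frac{\|\nabla\Pi f\|^2}{\mu V}+\Big(\Sigma-\frac\kappa r\Big)\|\Pi f\|^2,\qquad q_0(\Pi^\perp f)\ge V(\Sigma+c)\|\Pi^\perp f\|^2, \tag{16}
$$
where the first formula is read channel by channel. The ground states lie below the essential spectrum, so by Agmon's estimate they decay exponentially in $H^1$. Their norm on $d_{\rm int}\ge r^\epsilon/2$ is thus smaller than any power of $1/r$.

For the lower bound on $N$, multiply sections in the range of $\Pi$ by a cut-off in $d_{\rm int}/r^\epsilon$. By (15) and (16), $Q-\lambda\|\cdot\|^2$ is bounded above on these trial states by a direct sum of forms (1), with $a=6\epsilon$, a constant $C_0>0$, and $\mu\kappa^2/(4\nu^2)=\Sigma-\lambda$.

For the upper bound, choose $\chi_1^2+\chi_2^2=1$. Here $\chi_1$ is supported in the union of the images of the regions $\mathcal C_R$ for all $\{k_1,k_2\}$, and equals one where $r\ge2R$ and $d_{\rm int}\le r^\epsilon/2$. We can arrange that the error $w=|d\chi_1|^2+|d\chi_2|^2$ in (12) satisfies
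$$
w\le Cr^{-2}+Cr^{-2\epsilon}\,\mathbf 1_{\{d_{\rm int}\ge r^\epsilon/2\}} .
$$
In particular, $w$ tends to zero at infinity.

By Theorem 9, divergent clustering sequences in the support of $\chi_2$ have at least three clusters. Their thresholds exceed $\Sigma$. By (L) and Rellich's theorem,
$$
Q(\chi_2f)-\int w|\chi_2f|^2\ge\Sigma\|\chi_2f\|^2
$$
for $f$ in a fixed subspace of finite codimension.

For $h=\chi_1f$ we use $|h|^2\le2|\Pi h|^2+2|\Pi^\perp h|^2$ in the error term. By the decay of the ground states, the first part costs only $Cr^{-2}\|\Pi h\|^2$. For large $R$ the second part, together with the error in (15) for $\Pi^\perp h$, is absorbed by the gap $c$ in (16). On a fixed subspace of finite codimension, $Q-\lambda\|\cdot\|^2$ is therefore bounded below by a direct sum of forms (1) evaluated on $\Pi h$, now with $C_0<0$.

It remains to count the summands. If $k_1=k_2$ and $n_1\ne n_2$, the exchange identifies the channels $(n_1,n_2)$ and $(n_2,n_1)$. If $\gamma_1=\gamma_2$, it acts by $x\mapsto-x$ and a constant involution, so each component must be even or must be odd. The min-max principle and Lemma 1 now give (13). They also give (14) with error $O(\nu^{42\epsilon})$, and $\epsilon$ may be taken arbitrarily small. ∎

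### 5.3 The Laplace operator on functions

**Theorem 12.** *Let $H_\gamma$ act on functions, with $k\ge2$. If $k$ divides $n$, its spectrum is $[0,\infty)$. Otherwise $0<E(\gamma)<\Sigma(\gamma)$, there are infinitely many eigenvalues below $\Sigma(\gamma)$, and they obey (13).*

*Proof.* If $k\mid n$, the decomposition into $k$ equal parts has threshold zero. For $k\nmid n$ we use induction on $k$.

A vanishing threshold would require $E(\gamma_i)=0$ and $n_i/k_i=n/k\notin\mathbb Z$ for all $i$. The inductive hypothesis excludes this, so $\Sigma(\gamma)>0$.

Suppose that a minimising decomposition had at least three parts. Merging $\gamma_i$ and $\gamma_j$ changes its threshold by $E(\gamma_i+\gamma_j)-T(\gamma_i,\gamma_j)$. This is at most zero by Theorem 10, and so it vanishes. Thus $E(\gamma_i+\gamma_j)=\Sigma(\gamma_i+\gamma_j)$. By induction, $k_i+k_j$ divides $n_i+n_j$, and hence $T(\gamma_i,\gamma_j)=0$. It follows that $n_i/k_i=n_j/k_j\in\mathbb Z$ for all $i$ and $j$, which contradicts $k\nmid n$.

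So Theorem 11 applies. Finally, $E(\gamma)$ is an eigenvalue, and it is positive because a non-trivial flat line bundle has no non-zero parallel section. ∎

### 5.4 The Laplace operator on forms

Let $k$ and $n$ be coprime. Segal and Selby [19] proved that the corresponding eigenspace of $\mathbb Z_k$ in $H^*(M_k^0;\mathbb C)$ is one-dimensional, lies in degree $2k-2$, and is represented by a compactly supported form. It is therefore represented by a non-zero $L^2$ harmonic form.

To fix the multiplicities we need to know that there is no other such form. This is the coprime case of Sen's conjecture. It is deduced in [10], following [19], from the compactification announced there. We include a proof which does not rely on that compactification.

**Lemma 13.** *Let $H_\gamma$ act on forms, with $k\ge2$ and $n$ coprime. If $\Sigma(\gamma)>0$, then $\ker H_\gamma$ is one-dimensional and lies in degree $2k-2$.*

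*Proof.* The $j$th power sum $\pi_j$ of the roots of $q$ is a polynomial in $\zeta$, whose coefficients are harmonic functions on $M_k$. Using the Euclidean norm of the coefficients, put
$$
\tau=\Big(\sum_{j=1}^k\|\pi_j\|^{2k!/j}\Big)^{1/(2k!)} .
$$
Consider a divergent clustering sequence in $M^0_k$, and let $L=\max|x^i|\to\infty$. Pass to a subsequence along which $x^i/L$ converges. Let $X_i$ be the centres in the chart of Theorem 4. By Lemma 3,
$$
\pi_j=\sum_ik_i(\eta_{x^i+X_i})^j+o(L^{j-1})
$$
on balls of fixed radius. This holds first for admissible $\zeta$, hence for the coefficients, and by harmonicity also for their derivatives.

Let $\tau_0$ be the same function as $\tau$, formed from point particles of charges $k_i$. It is homogeneous of degree one, and smooth and positive away from the origin. The estimate above shows that $\tau-\tau(m_\alpha)$ converges smoothly to an affine function of the $X_i$, whose differential is $d\tau_0$ at the limit of $(x^i/L)$. That limit has centre of mass zero. By Euler's identity the differential is therefore non-zero along the configurations with fixed centre of mass.

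Thus $\tau$ is proper on $M_k^0$. Near infinity, $|\nabla\tau|$ is bounded above and below, and $\nabla^2\tau\to0$. The flow of $\nabla\tau/|\nabla\tau|^2$ identifies the end with $S\times[\tau_1,\infty)$, for a compact manifold $S$. For every $b>0$, the metric agrees with a product metric to within a factor $C_be^{b\tau}$.

Let $\psi\in\ker H_\gamma$ be exact. Since $\Sigma>0$, Agmon's estimate gives $e^{c\tau}\psi\in L^2$ for some $c>0$. Integrating along the flow, we can choose a primitive $\beta$ of $\psi$ with $e^{-c\tau}\beta\in L^2$. Integration by parts is then justified, and $\|\psi\|^2=\langle\beta,d^*\psi\rangle=0$. So $\ker H_\gamma$ injects into cohomology, and the result of Segal and Selby completes the proof. ∎

We can now prove our main result.

**Theorem 14.** *Let $H_\gamma$ act on forms, with $\gamma=(k,n)$ and $k\ge2$. If $k$ and $n$ have a common factor, the spectrum is $[0,\infty)$. If they are coprime, define $0<k_1<k$ by $k_1n\equiv1 \pmod k$. Then*
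$$
\sigma_{\rm ess}(H_\gamma)=[\Sigma,\infty),\qquad\Sigma=\frac1{k\,k_1(k-k_1)} .
$$
*For all $\epsilon,\delta>0$, as $\nu\to\infty$ with $\operatorname{dist}(\nu,\mathbb Z)\ge\delta$,*
$$
N\Big(\Sigma\Big(1-\frac1{4\nu^2}\Big)\Big)=16\sum_{2\le j<\nu}(j^2-1)+O(\nu^\epsilon). \tag{17}
$$
*On forms of degree $2k-4+b$, $0\le b\le4$, the same formula holds with $\binom4b$ in place of $16$.*

*Proof.* We have $E(\gamma)=0$ for coprime charges, by [19]. Any other charge is a sum of equal coprime charges, and this decomposition has threshold zero. This proves the first assertion and shows that $E$ vanishes identically.

Let $k$ and $n$ be coprime. Define $n_1$ by $k_1n-kn_1=1$, and put $\gamma_1=(k_1,n_1)$ and $\gamma_2=\gamma-\gamma_1$. These two vectors form a basis of $\mathbb Z^2$. Their slopes are
$$
t_1=\frac nk-\frac1{kk_1},\qquad t_2=\frac nk+\frac1{kk_2}.
$$
A charge with slope strictly between $t_1$ and $t_2$ is a combination of $\gamma_1$ and $\gamma_2$ with positive integer coefficients, so its magnetic charge is at least $k$. In any decomposition of $\gamma$, with magnetic charges $k_i'$ and slopes $t_i'$, all slopes therefore avoid the interval $(t_1,t_2)$. Hence
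$$
0\le\sum_ik_i'(t_i'-t_1)(t_i'-t_2)=\sum_ik_i'\Big(t_i'-\frac nk\Big)^2-\frac1{kk_1k_2}.
$$
Equality requires each part to be a multiple of $\gamma_1$ or $\gamma_2$, and so holds only for $\gamma=\gamma_1+\gamma_2$. This gives the value of $\Sigma$ and shows that the minimising decomposition is unique.

In particular $\Sigma>0$ for every coprime charge with $k\ge2$. Both $\gamma_i$ are coprime, so Lemma 13 gives $d_1=d_2=1$. We have $|s|=1$, $\kappa=1/(k_1k_2)$ and $\mu\kappa^2=\Sigma$, and (14) becomes (17).

All the constructions in the proof of Theorem 11 preserve degree. The product of the two ground states has degree $2k-4$, and the remaining factor is the exterior algebra of $\mathbb R^4$. This gives the last assertion. ∎

## 6 Conclusion

The Coulombic bound states established in [5] for two monopoles have counterparts for every magnetic charge. For $k=2$, our metric is half of the one used there, so that $\Sigma=\frac12$ corresponds to the threshold $\frac14$ of [5]. The Taub-NUT levels of [11] are $\frac14(1-1/(4j^2)+O(j^{-4}))$ in those units, in agreement with (17).

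In the supersymmetric theory, the threshold depends on the arithmetic of the charges. It is $1/20$ for $(5,1)$, for example, and $1/30$ for $(5,2)$. Measured in units of the threshold, however, the high levels are universal. By (17), for $0<\delta<\frac12$ the window $|\nu-j|<\delta$ contains $16(j^2-1)+O(j^\epsilon)$ eigenvalues, and the gap before the next window contains $O(j^\epsilon)$.

The proof shows how this is connected with duality. The cheapest way to break up a dyon of coprime charge is into two BPS dyons whose charges form a basis of the charge lattice. The group $SL(2,\mathbb Z)$ carries this pair, suitably ordered, to a monopole and a W-boson. That is the system described by the linearised YMH equations, whose eigenvalues are compared in [5] with the Coulomb levels $1-1/j^2$, $j\ge2$.

Our theorems concern the moduli space Hamiltonians. They do not address the coupling to massless radiation, through which these states may decay in the field theory. We have also left open the eigenvalues embedded in the continuum, such as those found in [5] for $k=2$ and even $n$, and the completeness of the scattering states.
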